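\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}

\let\epsilon\varepsilon
\let\phi=\varphi
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\EE{\mathcal E}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Gabrielov's rank theorem in positive characteristic]{Convergent algebraic series and\\ Gabrielov's rank theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Suppose that $k$ is a field of characteristic $p>0$ which is complete with respect to a nontrivial absolute value. We do not assume that $k$ is perfect. Let $k\{y_1,\ldots,y_n\}$ be the ring of convergent power series over $k$. A nonzero quotient of such a ring is called an analytic $k$-algebra. In this paper we prove that if a formal subvariety contains the image of an analytic map germ, and has the same dimension as this image, then the subvariety is convergent. In characteristic zero this is Gabrielov's rank theorem \cite{G2}.

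Fix a complete, algebraically closed valued extension $K$ of $k$. Write $u=(u_1,\ldots,u_m)$, and let $\nu$ be the order valuation of the quotient field $K((u))$ of $K[[u]]$. If $C\ne K$ is a $K$-subalgebra of $K[[u]]$, let $\kappa(C)$ be the residue field of the restriction of $\nu$ to the quotient field of $C$, and define
$$
\rk C=1+\trdeg_K\kappa(C).
$$
We set $\rk K=0$. Suppose that $A$ is an analytic $k$-algebra and $\phi:A\rightarrow K\{u\}$ is a local $k$-algebra homomorphism, with induced map $\hat\phi:\hat A\rightarrow K[[u]]$. The geometric, formal and analytic ranks of $\phi$ are
$$
r_1(\phi)=\rk K[\phi(A)],\qquad r_2(\phi)=\dim \hat A/\ker\hat\phi,\qquad r_3(\phi)=\dim A/\ker\phi.
$$
We always have $r_1\le r_2\le r_3$. For maps into $k\{u\}$, $r_1$ is the geometric rank used by Rond \cite{R}. In characteristic zero it is the generic rank of the Jacobian matrix. In characteristic $p$ the Jacobian does not measure the dimension of the image, as the Frobenius map shows.

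\begin{Theorem}\label{rank}
Suppose that $A$ is an analytic $k$-algebra and $\phi:A\rightarrow K\{u\}$ is a local $k$-algebra homomorphism such that $r_1(\phi)=r_2(\phi)$. Then $r_2(\phi)=r_3(\phi)$, and
$$
\ker\hat\phi=(\ker\phi)\hat A,\qquad \hat\phi(\hat A)\cap K\{u\}=\phi(A).
$$
\end{Theorem}

In Theorem \ref{singular} we extend this to maps into an arbitrary analytic domain. Example \ref{example} shows that the hypothesis on the ranks cannot be omitted. Theorem \ref{rank} is deduced from the following statement about algebraic series.

\begin{Theorem}\label{integral}
Suppose that $\psi:k\{x_1,\ldots,x_r\}\rightarrow K\{u\}$ is a local $k$-algebra homomorphism with $r_1(\psi)=r\ge1$. Suppose that $\sigma\in K\{u\}$ is integral over $\hat\psi(k[[x_1,\ldots,x_r]])$. Then $\sigma$ is integral over $\psi(k\{x_1,\ldots,x_r\})$.
\end{Theorem}

We recall what is known in characteristic zero. Osgood \cite{O} found a map with $r_1<r_2$, and Gabrielov \cite{G1} found one with $r_2<r_3$. Gabrielov then proved that $r_1=r_2$ implies $r_2=r_3$ over the complex numbers \cite{G2}. Another approach is due to Tougeron \cite{T}. Belotto da Silva, Curmi and Rond gave a complete modern proof \cite{BCR1}, and extended the theorem to other families of power series rings in characteristic zero \cite{BCR2}. There is an easier statement, which says that a formal series converges if its composition with an analytic map of maximal rank converges. It is treated by Moussu and Tougeron \cite{MT} and by Eakin and Harris \cite{EH}. Izumi \cite{I} characterized the condition $r_1=r_2$ by a linear estimate on orders of vanishing.

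The closest earlier work in positive characteristic is by Rond \cite{R}. He proves a monomialization theorem, and analogues of the theorems of Izumi and of Eakin and Harris. As far as we know, the rank theorem itself has remained open in characteristic $p$. The difficulty in Theorem \ref{integral} is that only one root of a formal polynomial is known to converge. In \cite{BCR1}, convergence is carried from one root to the others by means of the theorems of Newton--Puiseux and Abhyankar--Jung. Both of these fail in characteristic $p$.

The paper \cite{CK} of Cutkosky and Kashcheyeva determines when a series with coefficients in $\overline k$ is algebraic over $k((x_1,\ldots,x_r))$. They read off the inseparability of a series from the residue fields along a discrete valuation, and remove it by a single power of Frobenius. They show that a finite amount of data then governs all of the coefficients. Our argument has a similar outline, but concerns the size of the coefficients, in place of the field which they generate. We use their theorem to descend from $K$ to $k$.

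In \cite{CK} the finiteness comes from resolution of plane curve singularities. Here it comes from Chevalley's lemma and Cartier operators. We show that every coefficient of the trace of $\sigma^q$, for a suitable power $q$ of $p$, is obtained by applying Cartier operators to $\sigma^q$ and then evaluating one fixed linear form on jets of bounded order. The other roots never have to be expanded. The use of Cartier operators to compute coefficients of algebraic series goes back to Christol \cite{Ch}; see also \cite{SW}, and the geometric argument of Speyer which is developed in \cite{Br}. The contraction in Lemma \ref{bounded} is an analogue for norms of a familiar estimate for degrees (cf.\ \cite{An}). Our method does not apply in characteristic zero.

In Section 2 we work over $K$, and prove that traces converge. In Section 3 we prove Theorems \ref{integral} and \ref{rank}. In Section 4 we consider singular targets, and give an application to valuations whose rank increases under completion.

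We will use the following standard facts. Analytic algebras are Noetherian local rings, the completion of $k\{y\}$ is $k[[y]]$, the Weierstrass preparation theorem holds in $k\{y\}$, and a regular analytic algebra is a ring of convergent series \cite{GR}. Analytic algebras are Henselian and excellent (Theorem 2.1.5 \cite{Be}, Th\'eor\`eme 2.13 \cite{D}). Hence the completion of an analytic domain is a domain (18.9.2 \cite{EGA}).

The maximal ideal of a local ring $R$ is written as $m_R$. If $L$ is a ring and $q$ is a power of $p$, then $L^q$ is the subring of $q$-th powers. For $\rho>0$ we write
$$
\Big\|\sum a_Iu^I\Big\|_\rho=\sup_I|a_I|\rho^{|I|}.
$$
This norm is ultrametric and submultiplicative. A series converges if and only if its norm is finite for some $\rho>0$.

\section{Series over an algebraically closed field}

\begin{Lemma}\label{basic}
Suppose that $\xi_1,\ldots,\xi_r\in K[[u]]$ have no constant term, and let $\psi:K[[x_1,\ldots,x_r]]\rightarrow K[[u]]$ be the substitution $x_i\mapsto\xi_i$.
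\begin{enumerate}
\item All $K$-algebras $C$ with $K[\xi_1,\ldots,\xi_r]\subset C\subset\psi(K[[x]])$ have the same rank.
\item This rank is at most $r$. If it is equal to $r$, then $\psi$ is injective.
\item If $C\subset C'$ are $K$-subalgebras of $K[[u]]$ and $C'$ is integral over $C$, then $\rk C=\rk C'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The nonzero elements of $\kappa(C)$ are the quotients of leading forms of equal degree of elements of $C$. If $\psi(a)$ has order $N$, then its leading form is unchanged when $a$ is truncated in degree $N$. This proves (1).

The valuation $\nu$ dominates the Noetherian local domain $\psi(K[[x]])$. By Abhyankar's inequality \cite{Ab}, the rank of this ring is at most its dimension. This proves (2). Finally, (3) holds since an algebraic extension of valued fields induces an algebraic extension of residue fields.
\end{proof}

For the rest of this section, suppose that $r\ge1$, that $\xi_1,\ldots,\xi_r\in K\{u\}$ have no constant term, and that $\rk K[\xi_1,\ldots,\xi_r]=r$. We identify $x_i$ with $\xi_i$, so that $R=K[[x]]$ is a subring of $K[[u]]$. Let $F$ be the quotient field of $R$, let $E=K((u))$, and let $\EE$ be the quotient field of $K\{u\}$. For a power $q$ of $p$, define
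$$
E_q=E^q(x_1,\ldots,x_r),\qquad \EE_q=\EE^q(x_1,\ldots,x_r).
$$
Since $K$ is perfect, $F=F^q(x_1,\ldots,x_r)$. Thus $F\subset E_q$. Let $\Sigma=\{0,\ldots,p-1\}^r$.

The extension $E$ of $F$ need not be separable. We first show that one power of Frobenius corrects this.

\begin{Lemma}\label{separable}
There exists a power $q$ of $p$ such that the monomials $x^I$, for $I\in\Sigma$, are linearly independent over $E_q^p$.
\end{Lemma}

\begin{proof}
Let $d(q)=[E_q:E^q]$. We have $E_{pq}=E_q^p(x_1,\ldots,x_r)$ and $[E_q^p:E^{pq}]=d(q)$. Thus
$$
d(pq)=[E_q^p(x_1,\ldots,x_r):E_q^p]\,d(q).
$$
If the lemma is false, then the first factor on the right is at most $p^{r-1}$ for all $q$. Since $d(1)=1$, this gives
\begin{equation}\label{upper}
d(q)\le q^{r-1}\quad\text{for all }q.
\end{equation}

We now bound $d(q)$ from below by means of $\nu$. The value group of $E$ is $\ZZ$, and its residue field is $\kappa=K(u_2/u_1,\ldots,u_m/u_1)$. The value group of $E^q$ is $q\ZZ$, and its residue field is $\kappa^q$. Since $x_1\in E_q$, the ramification index of $E_q$ over $E^q$ is at least $q/\nu(x_1)$.

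Choose $z_1,\ldots,z_{r-1}\in\kappa(R)$ which are algebraically independent over $K$, and extend them to a transcendence basis $z_1,\ldots,z_{m-1}$ of $\kappa$. Let $\kappa_0=K(z_1,\ldots,z_{m-1})$. The residue field of $E_q$ contains $\kappa^q(z_1,\ldots,z_{r-1})$, and
$$
[\kappa^q(z_1,\ldots,z_{r-1}):\kappa^q]\ge
\frac{[\kappa_0^q(z_1,\ldots,z_{r-1}):\kappa_0^q]}{[\kappa^q:\kappa_0^q]}
=\frac{q^{r-1}}{[\kappa:\kappa_0]}.
$$
The degree of an extension is at least the product of its ramification index and residue degree. Hence
$$
d(q)\ge\frac{q^r}{\nu(x_1)[\kappa:\kappa_0]},
$$
which contradicts (\ref{upper}) for large $q$.
\end{proof}

We fix such a $q$. Suppose that $F'$ is a finite extension of $F$ which is contained in $E_q$. Then $[F':F'^p]=[F:F^p]=p^r$. By Lemma \ref{separable}, the $x^I$ with $I\in\Sigma$ are a basis of $F'$ over $F'^p$. In particular $F'=FF'^p$, so $F'$ is separable over $F$. Define the Cartier operators $\Lambda_I:F'\rightarrow F'$ by
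$$
a=\sum_{I\in\Sigma}x^I\Lambda_I(a)^p.
$$
They are additive, and $\Lambda_I(b^pa)=b\Lambda_I(a)$ for $a,b\in F'$. On $R$ they are given by
\begin{equation}\label{cartier}
\Lambda_I\Big(\sum_Lc_Lx^L\Big)=\sum_Lc_{pL+I}^{1/p}x^L.
\end{equation}
Let $\Tr:F'\rightarrow F$ be the trace. Since $\Tr(a^p)=\Tr(a)^p$, we have $\Tr(a)=\sum_Ix^I\Tr(\Lambda_I(a))^p$. Thus
\begin{equation}\label{commute}
\Tr\circ\Lambda_I=\Lambda_I\circ\Tr.
\end{equation}

The next lemma shows that these operators can be computed within the convergent series, without any knowledge of $F'$.

\begin{Lemma}\label{operators}
There exist additive maps $\lambda_I:\EE_q\rightarrow\EE_q$, for $I\in\Sigma$, such that
\begin{enumerate}
\item $\lambda_I(b^pa)=b\lambda_I(a)$ for all $a,b\in\EE_q$, and
\item $\lambda_I(a)=\Lambda_I(a)$ whenever $F'\subset E_q$ is finite over $F$ and $a\in F'\cap\EE_q$.
\end{enumerate}
\end{Lemma}

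\begin{proof}
The monomials in $u$ whose exponents are all less than $pq$ are a basis of $\EE$ over $\EE^{pq}$, and also of $E$ over $E^{pq}$. Thus $\EE$ and $E^{pq}$ are linearly disjoint over $\EE^{pq}$. Since $\EE^{pq}\subset\EE_q^p\subset\EE$, it follows that $\EE$ and $\EE_q^pE^{pq}=E_q^p$ are linearly disjoint over $\EE_q^p$.

By Lemma \ref{separable}, we may extend the $x^I$ to a basis $\{\omega_\alpha\}$ of $\EE_q$ over $\EE_q^p$. For $a\in\EE_q$, write $a=\sum_\alpha c_\alpha^p\omega_\alpha$ with $c_\alpha\in\EE_q$. Let $\lambda_I(a)$ be the $c_\alpha$ for which $\omega_\alpha=x^I$. This map is additive and satisfies (1).

The $\omega_\alpha$ remain linearly independent over $E_q^p$. If $a\in F'\cap\EE_q$, we obtain (2) by comparing the above expression with $a=\sum_Ix^I\Lambda_I(a)^p$.
\end{proof}

Let $v_i=u_i^q$, and let $D=K\{u\}^q=K\{v_1,\ldots,v_m\}$. The quotient field of $D$ is $\EE^q$. Norms of elements of $D$ will be taken in the variables $v$. Fix a basis $e_1,\ldots,e_s$ of $\EE_q$ over $\EE^q$ which consists of monomials in $x$, so that $e_j\in K\{u\}$.

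\begin{Lemma}\label{bounded}
Suppose that $h\in\EE_q$. Then there exist $0\ne\delta\in D$ and positive real numbers $\rho$ and $c$ such that the set
$$
\Omega=\Big\{\delta^{-2}\sum_{j=1}^sw_je_j\ \Big|\ w_j\in D\text{ and }\|w_j\|_\rho\le c\text{ for all }j\Big\}
$$
contains $h$, and $\lambda_I(\Omega)\subset\Omega$ for all $I\in\Sigma$.
\end{Lemma}

\begin{proof}
Every $a=\sum a_Lv^L\in D$ has an expression $a=\sum_Jv^J\Theta_J(a)^p$, where $J$ runs through $\{0,\ldots,p-1\}^m$ and $\Theta_J(a)=\sum_La_{pL+J}^{1/p}v^L$. For $0<\rho\le1$ we have
\begin{equation}\label{root}
\|\Theta_J(a)\|_\rho\le\rho^{-m}\|a\|_\rho^{1/p},
\end{equation}
since $|a_{pL+J}|\rho^{p|L|}\le\rho^{-|J|}\|a\|_\rho$ and $|J|\le pm$.

Let $W=De_1\oplus\cdots\oplus De_s$. The norm of an element of $W$ will be the largest of the norms of its coordinates. Choose $0\ne\delta\in D$ such that $\delta h$ and the finitely many elements $\delta\lambda_I(v^Je_j)$ are in $W$. Choose $0<\rho\le1$ so that these elements and $\delta$ have finite norm.

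Suppose that $w\in W$ has finite norm, and write $\delta^{p-2}w=\sum_ja_je_j$. By (1) of Lemma \ref{operators},
$$
\delta^2\lambda_I(\delta^{-2}w)=\delta\lambda_I(\delta^{p-2}w)=\sum_{j,J}\Theta_J(a_j)\cdot\delta\lambda_I(v^Je_j)\in W.
$$
By (\ref{root}), there is a constant $c_0$, which is independent of $w$ and $I$, such that
$$
\|\delta^2\lambda_I(\delta^{-2}w)\|_\rho\le c_0\|w\|_\rho^{1/p}.
$$
It now suffices to take $c$ so large that $c\ge\|\delta^2h\|_\rho$ and $c\ge c_0c^{1/p}$.
\end{proof}

\begin{Theorem}\label{trace}
Suppose that $F'$ is a finite extension of $F$ which is contained in $E_q$, and that $h\in F'\cap\EE_q$ is integral over $R$. Then $\Tr(h)\in K\{x\}$.
\end{Theorem}

\begin{proof}
Let $S$ be the integral closure of $R$ in $F'$, and let
$$
M=\{a\in F'\mid\Tr(aS)\subset R\}.
$$
Since $R$ is normal and $F'$ is separable over $F$, $M$ is a finitely generated $R$-module which contains $S$. In particular, $h\in M$. If $a\in M$ and $b\in S$, then by (\ref{cartier}) and (\ref{commute}),
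$$
\Tr(b\Lambda_I(a))=\Tr(\Lambda_I(b^pa))=\Lambda_I(\Tr(b^pa))\in R.
$$
Thus $\Lambda_I(M)\subset M$.

Let $\delta$, $\rho$, $c$ and $\Omega$ be as in Lemma \ref{bounded}. By (2) of Lemma \ref{operators}, the set $M\cap\Omega$ contains $h$ and is mapped into itself by every $\Lambda_I$.

For $a\in M$, let $\ell(a)\in K$ be the constant term of $\Tr(a)\in K[[x]]$. The map $\ell$ is $K$-linear, and vanishes on $m_RM$. We will show that $\ell$ is bounded on $M\cap\Omega$.

Choose $0\ne\epsilon\in K[[u]]$ such that $\epsilon M\subset K[[u]]$. Let $\mathfrak n$ be the maximal ideal of $K[[u]]$, and define
$$
M_N=\{a\in M\mid\epsilon\delta^2a\in\mathfrak n^N\}.
$$
The $M_N$ are a decreasing sequence of $R$-submodules of $M$ whose intersection is zero. Chevalley's lemma (Theorem 13, Chapter VIII \cite{ZS}) states that in a complete Noetherian local ring, a decreasing sequence of ideals with zero intersection is eventually contained in any given power of the maximal ideal. We apply it to the ring $R\oplus M$ in which $M$ has square zero. The square of the maximal ideal of this ring meets $M$ in $m_RM$. Hence there exists $N$ such that $M_N\subset m_RM$.

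Thus $\ell$ factors through $M/M_N$. Multiplication by $\epsilon\delta^2$ embeds this space in $K[[u]]/\mathfrak n^N$. So there is a $K$-linear form $\tilde\ell$ on $K[[u]]$, vanishing on $\mathfrak n^N$, such that
$$
\ell(a)=\tilde\ell(\epsilon\delta^2a)\quad\text{for all }a\in M.
$$
If $a=\delta^{-2}\sum_jw_je_j\in M\cap\Omega$, then $\ell(a)=\sum_j\tilde\ell(\epsilon e_jw_j)$. This is a fixed linear combination of the coefficients of $w_1,\ldots,w_s$ in degree less than $N$. Each of these finitely many coefficients is bounded on $\Omega$. Hence there exists $c_1\ge1$ such that
\begin{equation}\label{ell}
|\ell(a)|\le c_1\quad\text{for all }a\in M\cap\Omega.
\end{equation}

Write $\Tr(h)=\sum_L\gamma_Lx^L$, and suppose that $0\ne L\in\NN^r$. Let $t$ be the least integer such that $p^t>|L|$, so that $p^t\le p|L|$. Expand
$$
L=I_0+pI_1+\cdots+p^{t-1}I_{t-1}
$$
with $I_0,\ldots,I_{t-1}\in\Sigma$. By (\ref{cartier}) and (\ref{commute}),
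$$
\gamma_L=\ell\big(\Lambda_{I_{t-1}}\cdots\Lambda_{I_1}\Lambda_{I_0}(h)\big)^{p^t}.
$$
The argument of $\ell$ is in $M\cap\Omega$. By (\ref{ell}), $|\gamma_L|\le c_1^{p|L|}$. Thus $\Tr(h)$ converges.
\end{proof}

\begin{Corollary}\label{minimal}
Suppose that $\sigma\in K\{u\}$ is integral over $R$. Then the minimal polynomial of $\sigma^q$ over $F$ has coefficients in $K\{x\}$.
\end{Corollary}

\begin{proof}
Let $h=\sigma^q\in\EE_q$, and let $F'=F(h)\subset E_q$. Let
$$
P(T)=T^d+b_{d-1}T^{d-1}+\cdots+b_0
$$
be the minimal polynomial of $h$ over $F$. Since $R$ is normal, the $b_i$ are in $R$. They satisfy the linear equations
$$
\sum_{i=0}^{d-1}b_i\Tr(h^{i+j})=-\Tr(h^{d+j})\quad\text{for }0\le j\le d-1.
$$
The determinant of this system is nonzero, since $F'$ is separable over $F$. All of the traces are in $K\{x\}$ by Theorem \ref{trace}. By Cramer's rule, the $b_i$ are in the quotient field of $K\{x\}$. This field meets $R$ in $K\{x\}$, since $R$ is faithfully flat over $K\{x\}$.
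\end{proof}

\section{Series over a nonclosed field}

We now return to the field $k$. Let $\overline k$ be its algebraic closure in $K$. We will use the following half of Theorem 1.1 of \cite{CK}.

\begin{Theorem}[Cutkosky and Kashcheyeva]\label{CK}
If $b\in\overline k[[x_1,\ldots,x_r]]$ is algebraic over $k((x_1,\ldots,x_r))$, then there is an integer $t\ge0$ such that the $p^t$-th powers of the coefficients of $b$ all lie in one finite extension of $k$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{integral}]
Let $\xi_i=\psi(x_i)$. By (1) of Lemma \ref{basic}, $\rk K[\xi_1,\ldots,\xi_r]=r$. Thus the results of Section 2 apply, and we regard $k[[x]]\subset K[[x]]$ as subrings of $K[[u]]$. By Corollary \ref{minimal}, the minimal polynomial $P$ of $\sigma^q$ over $K((x))$ is in $K\{x\}[T]$.

Since $\sigma^q$ is integral over $k[[x]]$, $P$ divides a monic polynomial with coefficients in $k[[x]]$. Thus every coefficient $b\in K\{x\}$ of $P$ is algebraic over $k((x))$. The group of all field automorphisms of $K$ over $k$ acts on $K[[x]]$ through the coefficients, and $b$ has a finite orbit. An element of $K$ which is transcendental over $k$ has an infinite orbit. Hence $b\in\overline k[[x]]$.

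By Theorem \ref{CK}, there exist $t$ and a finite extension $k_1$ of $k$ such that $P^{p^t}\in k_1\{x\}[T]$. After increasing $t$, we may take $k_1$ to be separable, and then Galois, over $k$. Let $G$ be its Galois group. The elements of $G$ preserve the absolute value, since $k$ is complete. Thus
$$
Q=\prod_{\tau\in G}\tau\big(P^{p^t}\big)
$$
is a monic polynomial with coefficients in $k\{x\}$. We have $Q(\sigma^q)=0$, so $\sigma$ is integral over $k\{x\}$.
\end{proof}

\begin{Lemma}\label{normalization}
Suppose that $A$ is an analytic $k$-algebra and $\phi:A\rightarrow K\{u\}$ is a local $k$-algebra homomorphism. Let $r=r_2(\phi)$. Then there exist $a_1,\ldots,a_r\in m_A$ such that the map $\psi:k\{x_1,\ldots,x_r\}\rightarrow K\{u\}$ defined by $\psi(x_i)=\phi(a_i)$ has the following properties.
\begin{enumerate}
\item $\hat\phi(\hat A)$ is finite over $\hat\psi(k[[x]])$.
\item $r_1(\psi)=r_1(\phi)$.
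\end{enumerate}
In particular, $r_1(\phi)\le r_2(\phi)\le r_3(\phi)$.
\end{Lemma}

\begin{proof}
The ring $S=\hat\phi(\hat A)$ is a complete local domain of dimension $r$ with residue field $k$, and $\phi(A)$ is dense in $S$. So we can choose $a_1,\ldots,a_r\in m_A$ whose images are a system of parameters of $S$. Then (1) holds. We have inclusions
$$
K[\psi(k\{x\})]\subset K[\phi(A)]\subset K[S],
$$
and $K[S]$ is integral over $K[\hat\psi(k[[x]])]$. By (1) and (3) of Lemma \ref{basic}, the first and last of these three rings have the same rank. This proves (2).

By (2) of Lemma \ref{basic}, $r_1(\psi)\le r$. Finally, $r_2(\phi)\le r_3(\phi)$ since $S$ is a quotient of the completion of $A/\ker\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $r=r_1(\phi)=r_2(\phi)$. If $r=0$, then $\hat\phi(\hat A)=k$ and the conclusions are clear. Suppose that $r\ge1$, and let $a_1,\ldots,a_r$ and $\psi$ be as in Lemma \ref{normalization}. Let $\overline A=A/\ker\phi$.

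By Theorem \ref{integral}, every element of $\overline A\cong\phi(A)$ is integral over $\psi(k\{x\})$. Thus every element of the local ring $\overline A/(a_1,\ldots,a_r)$ is algebraic over $k$, and this ring has dimension zero. Hence $r_3(\phi)=\dim\overline A\le r$, and so $r_3(\phi)=r$.

The completion $\hat A/(\ker\phi)\hat A$ of $\overline A$ is a domain of dimension $r$. It surjects onto $\hat\phi(\hat A)$, which also has dimension $r$. This surjection must be an isomorphism, so $\ker\hat\phi=(\ker\phi)\hat A$.

It remains to prove the last equality. Suppose that $h\in\hat A$ and $\hat\phi(h)$ converges. After subtracting a constant, we may assume that $h\in m_{\hat A}$. Write $A=k\{y\}/\mathfrak a$, and let $A'=k\{y,z\}/\mathfrak ak\{y,z\}$, where $z$ is one new variable. Extend $\phi$ to $\phi':A'\rightarrow K\{u\}$ by $\phi'(z)=\hat\phi(h)$. The maps $\hat\phi'$ and $\hat\phi$ have the same image. Thus
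$$
r=r_1(\phi)\le r_1(\phi')\le r_2(\phi')=r.
$$
By what we have already proved,
$$
z-h\in\ker\hat\phi'=(\ker\phi')\hat A'.
$$
Reducing modulo $m_A$, we see that the image of $\ker\phi'$ in $k[[z]]$ generates the ideal $(z)$. So some $g\in\ker\phi'$ reduces to a series of order exactly one in $z$. By the Weierstrass preparation theorem, $g$ is a unit times $z-h'$ for some $h'\in A$. Then $\phi(h')=\phi'(z)=\hat\phi(h)$.
\end{proof}

The following example adapts the constructions of Osgood \cite{O} and Gabrielov \cite{G1} to our setting.

\begin{Example}\label{example}
There is a map $\phi:k\{x_1,x_2,x_3\}\rightarrow k\{u_1,u_2\}$ with $r_1(\phi)=2$ and $r_2(\phi)=3$, such that $\hat\phi(k[[x]])\cap k\{u\}\ne\phi(k\{x\})$.
\end{Example}

\begin{proof}
Choose $\pi\in k$ with $0<|\pi|<1$, and let $\xi=\sum_{j\ge1}\pi^{j^2}u_2^j$. The norm $\|\xi\|_\rho$ is finite for all $\rho$, and grows faster than any power of $\rho$. Since these norms are multiplicative on entire series, $\xi$ is transcendental over $k(u_2)$. Define $\phi$ by
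$$
x_1\mapsto u_1,\qquad x_2\mapsto u_1u_2,\qquad x_3\mapsto u_1\xi.
$$
The residue of $\phi(x_2)/\phi(x_1)^2$ is $u_2/u_1$, so $r_1(\phi)=2$. A form $g$ of degree $n$ is mapped to $u_1^ng(1,u_2,\xi)$. Thus $\hat\phi$ is injective, and $r_2(\phi)=3$. The series
$$
h=\sum_{n\ge1}\pi^{-n^2}\Big(x_1^{n-1}x_3-\sum_{j=1}^n\pi^{j^2}x_1^{n-j}x_2^j\Big)
$$
diverges, but
$$
\hat\phi(h)=\sum_{n\ge1}\sum_{j>n}\pi^{j^2-n^2}u_1^nu_2^j
$$
converges. Since $\hat\phi$ is injective, $\hat\phi(h)\notin\phi(k\{x\})$.
\end{proof}

\section{Singular targets and valuations}

Suppose that $B$ is an analytic $k$-algebra which is a domain of dimension $m\ge1$. A {\it parametrization} of $B$ will be a local $k$-algebra homomorphism $\theta:B\rightarrow K\{u_1,\ldots,u_m\}$ with $r_1(\theta)=m$. By Lemma \ref{normalization}, we then have $r_2(\theta)=m$. Since $\hat B$ is a domain of dimension $m$, $\hat\theta$ is injective.

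Parametrizations can be found without resolution of singularities. It is here that we need to allow coefficients in $K$ in Theorem \ref{rank}.

\begin{Lemma}\label{param}
Every analytic domain $B$ of dimension $m\ge1$ has a parametrization.
\end{Lemma}

\begin{proof}
Write $B=k\{y\}/\mathfrak b$. The ring $K\{y\}/\mathfrak bK\{y\}$ has the same Hilbert--Samuel function as $B$, so it has a quotient $B'$ which is a domain of dimension $m$. Let $Y$ be the normalization of the blow up of $m_{B'}$. Since $B'$ is excellent, $Y$ is proper over $\mbox{Spec}(B')$, and its singular locus is closed of codimension at least two.

The closed fiber of $Y$ is the support of a nonzero effective Cartier divisor. So it contains a closed point $\eta$ at which $Y$ is regular. The local ring $\mathcal O_{Y,\eta}$ has residue field $K$, and has dimension $m$ by the dimension formula. Write it as the localization of $B'[z_1,\ldots,z_s]/J$ at the ideal generated by $m_{B'}$ and the $z_i$. The analytic $K$-algebra $B'\{z_1,\ldots,z_s\}/(J)$ has the same completion as $\mathcal O_{Y,\eta}$. Thus it is regular, and isomorphic to $K\{u_1,\ldots,u_m\}$. Let $\theta$ be the composition
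$$
B\rightarrow B'\subset\mathcal O_{Y,\eta}\subset K\{u_1,\ldots,u_m\}.
$$
Every form in $u$ is the leading form of an element of $\mathcal O_{Y,\eta}$, and this ring has the same quotient field as $B'$. Hence $\rk B'=m$. Applying (1) of Lemma \ref{basic} to the series $\theta(y_i)$, we obtain $r_1(\theta)=\rk B'=m$.
\end{proof}

For a homomorphism $\phi:A\rightarrow B$ of analytic $k$-algebras, $r_2(\phi)$ and $r_3(\phi)$ are defined as before. We measure its geometric rank by composing with a parametrization of $B$.

\begin{Theorem}\label{singular}
Suppose that $\phi:A\rightarrow B$ is a homomorphism of analytic $k$-algebras, where $B$ is a domain of positive dimension. Suppose that $r_1(\theta\phi)=r_2(\phi)$ for some parametrization $\theta$ of $B$. Then $r_2(\phi)=r_3(\phi)$, and
$$
\ker\hat\phi=(\ker\phi)\hat A,\qquad\hat\phi(\hat A)\cap B=\phi(A).
$$
\end{Theorem}

\begin{proof}
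Since $\hat\theta$ is injective, $\phi$ and $\theta\phi$ have the same kernel, and so do their completions. Thus Theorem \ref{rank} applies to $\theta\phi$, and gives the first two conclusions.

Suppose that $h\in\hat A$ and $\hat\phi(h)\in B$. Then $\hat\theta\hat\phi(h)$ converges, so by Theorem \ref{rank} it is equal to $\theta\phi(h')$ for some $h'\in A$. Hence $\hat\phi(h)=\phi(h')$.
\end{proof}

Now suppose that $A$ is an analytic domain of positive dimension, and $\phi:A\rightarrow K\{u\}$ is an injective local $k$-algebra homomorphism. Then $\nu\circ\phi$ is a discrete valuation of rank 1 which dominates $A$. The elements of infinite value in $\hat A$ form the prime ideal $\ker\hat\phi$. When this ideal is nonzero, the valuation has an extension of higher rank which dominates $\hat A$.

For excellent local domains of dimension two, it is shown in Section 4 of \cite{CK} that the residue field of a discrete valuation of rank 1 decides whether its rank increases under completion. We obtain the following criterion in all dimensions, for valuations which are defined by convergent series.

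\begin{Corollary}\label{valuation}
Suppose that $A$ is an analytic domain over $k$, and $\phi:A\rightarrow K\{u\}$ is an injective local $k$-algebra homomorphism. If $r_1(\phi)\ge\dim A-1$, then $\hat A$ has no nonzero element of infinite value. In this case $\nu\circ\hat\phi$ is a valuation on $\hat A$ with the same value group as $\nu\circ\phi$.
\end{Corollary}

\begin{proof}
Suppose that $\ker\hat\phi\ne0$. Since $\hat A$ is a domain,
$$
\dim A-1\le r_1(\phi)\le r_2(\phi)\le\dim A-1.
$$
By Theorem \ref{rank}, $\ker\hat\phi=(\ker\phi)\hat A=0$, a contradiction. Thus $\hat\phi$ is injective. The value groups agree because every nonzero element of $\hat A$ has the same value as a sufficiently close approximation in $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} S. Abhyankar, {\it On the valuations centered in a local domain}, Amer. J. Math. 78 (1956), 321--348.

\bibitem{An} G. Anderson, {\it An elementary approach to $L$-functions mod $p$}, J. Number Theory 80 (2000), 291--303.

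\bibitem{BCR1} A. Belotto da Silva, O. Curmi and G. Rond, {\it A proof of A. Gabrielov's rank theorem}, J. \'Ec. polytech. Math. 8 (2021), 1329--1396.

\bibitem{BCR2} A. Belotto da Silva, O. Curmi and G. Rond, {\it On rank theorems for morphisms of local rings}, arXiv preprint, 2022.

\bibitem{Be} V. Berkovich, {\it \'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IHES 78 (1993), 5--161.

\bibitem{Br} A. Bridy, {\it Automatic sequences and curves over finite fields}, Algebra Number Theory 11 (2017), 685--712.

\bibitem{Ch} G. Christol, {\it Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. 9 (1979), 141--145.

\bibitem{CK} S. D. Cutkosky and O. Kashcheyeva, {\it Algebraic series and valuation rings over nonclosed fields}, J. Pure Appl. Algebra 212 (2008), 1996--2010.

\bibitem{D} A. Ducros, {\it Les espaces de Berkovich sont excellents}, Ann. Inst. Fourier 59 (2009), 1443--1552.

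\bibitem{EH} P. Eakin and G. Harris, {\it When $\Phi(f)$ convergent implies $f$ is convergent}, Math. Ann. 229 (1977), 201--210.

\bibitem{G1} A. M. Gabrielov, {\it The formal relations between analytic functions}, Funkcional. Anal. i Prilo\v zen. 5 (1971), 64--65.

\bibitem{G2} A. M. Gabrielov, {\it Formal relations among analytic functions}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 1056--1090.

\bibitem{GR} H. Grauert and R. Remmert, {\it Analytische Stellenalgebren}, Springer, 1971.

\bibitem{EGA} A. Grothendieck and J. Dieudonn\'e, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IHES 32 (1967).

\bibitem{I} S. Izumi, {\it Gabrielov's rank condition is equivalent to an inequality of reduced orders}, Math. Ann. 276 (1986), 81--89.

\bibitem{MT} R. Moussu and J.-C. Tougeron, {\it Fonctions compos\'ees analytiques et diff\'erentiables}, C. R. Acad. Sci. Paris 282 (1976), 1237--1240.

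\bibitem{O} W. F. Osgood, {\it On functions of several complex variables}, Trans. Amer. Math. Soc. 17 (1916), 1--8.

\bibitem{R} G. Rond, {\it Homomorphisms of local algebras in positive characteristic}, J. Algebra 322 (2009), 4382--4407.

\bibitem{SW} H. Sharif and C. Woodcock, {\it Algebraic functions over a field of positive characteristic and Hadamard products}, J. London Math. Soc. 37 (1988), 395--403.

\bibitem{T} J.-C. Tougeron, {\it Sur les racines d'un polyn\^ome \`a coefficients s\'eries formelles}, Lecture Notes in Math. 1420, Springer, 1990, 325--363.

\bibitem{ZS} O. Zariski and P. Samuel, {\it Commutative Algebra, Volume II}, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
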